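\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{CorollaryC1}{Corollary C.1}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title[Pressure along disks]{Variational principles for pressure along disks without uniform expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

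\begin{document}

\begin{abstract}
The variational principle for unstable pressure, due to Hu, Wu and Zhu, concerns the uniformly expanded foliation of a partially hyperbolic diffeomorphism. We prove two variational principles that assume neither expansion nor an invariant foliation. The first holds along the dominating bundle of any dominated splitting of a $C^1$ diffeomorphism, and contains both the unstable and the classical principle. The second holds for every $C^\infty$ diffeomorphism and every dimension $k$: the largest pressure of a smooth $k$-disk is the maximum, over ergodic measures, of a $k$-dimensional metric entropy plus the integral of the potential. It is attained by a disk inside a typical unstable manifold of a maximizing measure. For the zero potential this proves, for diffeomorphisms, the variational principle for dimensional entropies conjectured by Buzzi.
\end{abstract}

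\maketitle

\section{Introduction}

Topological pressure counts orbits with weights, and the variational principle \cite{Wa} identifies it with the supremum of the free energies of the invariant measures. For a smooth system one can count only the orbits that start on a disk of a prescribed direction or dimension. One then asks which part of the metric entropy this count detects.

For a $C^1$ partially hyperbolic diffeomorphism and disks in the strong unstable leaves, the answer is known. Hu, Hua and Wu \cite{HHW} treated the zero potential, and Hu, Wu and Zhu \cite[Theorem A]{HWZ} proved that
\begin{equation}\label{e:HWZ}
P^u(f,\varphi)=\sup_\mu\Big\{h^u_\mu(f)+\int\varphi\,d\mu\Big\}
\end{equation}
for every continuous $\varphi$. Here $h^u_\mu(f)$ is the partial entropy of Ledrappier and Young \cite{LY2} along the unstable foliation; see also \cite{Ya} and the survey \cite{Ta}. The formula has been extended to endomorphisms \cite{WWuZ} and to sub-additive potentials \cite{ZLZ}. These extensions keep the uniform expansion.

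Without uniform expansion, much is known about individual measures. Cogswell \cite{Co} and Zang \cite{Za} compare metric and partial entropies with the growth of Pesin unstable manifolds. Partial entropies of $C^1$ diffeomorphisms with a dominated splitting are studied by Wang, Wang and Zhu \cite{WWZ}, by Gan, Tong and Yang \cite{GTY}, and by Tong \cite{To}. For their semicontinuity, see Liao, Tao, Tong and Yang \cite{LTTY} and the work of Hu and Wu discussed there. A variational principle needs a step in the other direction: starting from a complicated disk, one must produce a measure whose entropy is carried by disks of the same kind. Buzzi \cite{Bu} conjectured a statement of this type for $C^\infty$ maps. It says that the supremum $h^k_{\rm top}(f)$ of the entropies of smooth $k$-disks can be computed on disks inside unstable manifolds of typical points. For $k=\dim M$ and $f$ a diffeomorphism, this follows from \cite{Co} and the existence of a measure of maximal entropy \cite{Ne}. We know of no proof for general $k$.

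The purpose of this paper is to remove partial hyperbolicity from \eqref{e:HWZ}. We first prove the formula along the bundle $F$ of an arbitrary dominated splitting $E\oplus F$ over a compact invariant set of a $C^1$ diffeomorphism (Theorem A). The bundle $F$ need not be expanded or integrable. The metric entropy that appears is identified for every ergodic measure (Theorem B), and \eqref{e:HWZ} is a special case. For $C^\infty$ diffeomorphisms we then drop the splitting as well. We prove a variational principle for the pressure of $k$-disks and show that both of its suprema are attained (Theorem C). Buzzi's conjecture for diffeomorphisms follows (Corollary C.1). Non-invertible maps, which his conjecture also includes, are not treated.

As in \cite{HHW,HWZ}, we start from Misiurewicz's empirical measures \cite{Mi}. Since there is no foliation to condition on, we record along each orbit a small disk through the current point, and pass to a stationary process of pointed disks. This follows the idea of Furstenberg's CP-processes \cite{Fu}. In the smooth case the disks are controlled by Yomdin's theory \cite{Yo,Gr}. Ben Ovadia and Burguet \cite{BB} also use that theory to build measures that disintegrate along disks in unstable leaves, in their case with absolutely continuous conditionals. Our limit disks need not lie in unstable manifolds. An inequality for increasing $\sigma$-algebras (Lemma \ref{l:super}), combined with the theorem of Ledrappier and Young \cite{LY1}, shows that intersecting them with unstable manifolds costs no entropy.

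Section \ref{s:def} contains the definitions and the results. Section \ref{s:dec} treats the entropy of decompositions of a measure, and Section \ref{s:proc} constructs the stationary process. Theorems A and B are proved in Section \ref{s:dom}, and Theorem C in Section \ref{s:smooth}.

\section{Definitions and statements of results}\label{s:def}

Let $M$ be a compact connected Riemannian manifold without boundary, $f$ a $C^1$ diffeomorphism of $M$, and $\varphi\in C(M,\R)$. Put $L=\max_x\|D_xf\|\ge1$, $S_n\varphi=\sum_{i<n}\varphi\circ f^i$ and $d_n(x,y)=\max_{0\le i<n}d(f^ix,f^iy)$. A set is \emph{$(n,\e)$-separated} if its distinct points are at $d_n$-distance greater than $\e$. For nonempty $Y\subset M$ let
\begin{gather*}
Z_n(Y,\e)=\sup\Big\{\sum_{y\in\Gamma}e^{S_n\varphi(y)}:\Gamma\subset Y\text{ is $(n,\e)$-separated}\Big\},\\
P(f,\varphi,Y)=\lim_{\e\to0}\limsup_{n\to\infty}\frac1n\log Z_n(Y,\e).
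\end{gather*}
This number is finite and does not depend on the Riemannian metric. It is monotone in $Y$ and takes the same value on $Y$ and $fY$. On a finite union it is the maximum of its values on the pieces.

For an invariant compact set $\Lambda$, let $\M_f(\Lambda)$ and $\M^e_f(\Lambda)$ be the sets of invariant and of ergodic probability measures on $\Lambda$. For a partition $\alpha$ write $\alpha_m^n=\bigvee_{i=m}^nf^{-i}\alpha$ and $\alpha^-=\alpha_{-\infty}^0$. A partition or $\sigma$-algebra $\xi$ is \emph{increasing} if $f^{-1}\xi\ge\xi$. A measurable partition $\eta$ is \emph{subordinate} to a family of immersed manifolds $W(x)$ if, for almost every $x$, the atom $\eta(x)$ lies in $W(x)$ and contains a neighborhood of $x$ in $W(x)$.

\begin{definition}
A \emph{decomposition} of $\mu\in\M_f(M)$ is a Borel probability measure $\lambda$ on the space of probability measures on $M$ such that $\mu=\int\nu\,d\lambda(\nu)$. Its \emph{entropy} is
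\[
h(\lambda)=\sup_\gamma\limsup_{n\to\infty}\frac1n\int H_\nu(\gamma_0^{n-1})\,d\lambda(\nu),
\]
where $\gamma$ ranges over finite Borel partitions. If $\lambda$ is the law of the conditional measures of $\mu$ on a measurable partition $\eta$, we write $h_\mu(f|\eta)$ for $h(\lambda)$, as in \cite{HWZ}.
\end{definition}

\subsection{Dominated splittings}
Let $\Lambda$ be a compact invariant set with a dominated splitting $T_\Lambda M=E\oplus F$, where $F\ne0$ and $E=0$ is allowed. By \cite{Go} we may choose the metric so that, for some $\chi<1$,
\[
\|Df|_{E_x}\|\le\chi\,\|Df|_{F_x}\|_{\min}\qquad(x\in\Lambda),
\]
where $\|A\|_{\min}=\|A^{-1}\|^{-1}$. For $x\in\Lambda$ and $y$ near $x$, split $\exp_x^{-1}y=v^E+v^F$. Define the \emph{slope} $s(x,y)=|v^E|/|v^F|\in[0,\infty]$, with $s(x,x)=0$.

The plaque family theorem \cite[Theorem 5.5]{HPS} provides compact $C^1$ disks $\W(x)$, $x\in\Lambda$, with the following properties. The disk $\W(x)$ is the image under $\exp_x$ of a graph over a ball of $F_x$. It is tangent to $F_x$ at $x$ and depends continuously on $x$ in the $C^1$ topology. Writing $\W(x,\delta)=\W(x)\cap\overline{B(x,\delta)}$, we have $f^{\pm1}\W(x,\delta)\subset\W(f^{\pm1}x)$ for all small $\delta$, uniformly in $x$. We shrink the plaques so that $s(y,z)\le1$ whenever $y,z\in\Lambda$ lie in one plaque.

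For a finite Borel partition $\alpha$ of $M$ and $x\in\Lambda$, put
\[
\alpha^F(x)=\{y\in\Lambda\cap\alpha^-(x):\ s(f^{-i}x,f^{-i}y)\le1\text{ for all }i\ge0\}.
\]
Lemma \ref{l:part} gives $\e_0>0$ such that $\alpha^F$ is an increasing measurable partition of $\Lambda$ whenever $\diam\alpha\le\e_0$.

\begin{definition}
The \emph{pressure along $F$} and the \emph{entropy of $\mu\in\M_f(\Lambda)$ along $F$} are
\[
P^F(f,\varphi)=\lim_{\delta\to0}\sup_{x\in\Lambda}P(f,\varphi,\W(x,\delta)\cap\Lambda),\qquad
h^F_\mu(f)=\sup_{\diam\alpha\le\e_0}H_\mu(f^{-1}\alpha|\alpha^F).
\]
\end{definition}

The second quantity does not change when $\e_0$ is decreased (Lemma \ref{l:part}).

\begin{TheoremA}
Let $f$ be a $C^1$ diffeomorphism with a dominated splitting $E\oplus F$ over $\Lambda$. For every $\varphi\in C(M,\R)$,
\[
P^F(f,\varphi)=\sup_{\mu\in\M_f(\Lambda)}\Big\{h^F_\mu(f)+\int\varphi\,d\mu\Big\}
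=\sup_{\mu\in\M^e_f(\Lambda)}\Big\{h^F_\mu(f)+\int\varphi\,d\mu\Big\}.
\]
In particular $P^F(f,\varphi)$ does not depend on the plaque family. Moreover, for every small $\delta>0$,
\[
P^F(f,\varphi)=\lim_{\e\to0}\limsup_{n\to\infty}\frac1n\log\sup_{x\in\Lambda}Z_n(\W(x,\delta)\cap\Lambda,\e).
\]
\end{TheoremA}

Suppose that all Lyapunov exponents along $F$ are positive $\mu$-almost everywhere. The $C^1$ unstable manifold theorem \cite[Section 8]{ABC} then gives, for almost every $x$, an injectively immersed manifold $W^F(x)$, and any two of these are equal or disjoint. For small $\delta=\delta(x)$, the disk $\W(x,\delta)$ is a neighborhood of $x$ in $W^F(x)$, and its images under $f^{-i}$ lie in $\W(f^{-i}x)$ and shrink exponentially.

\begin{TheoremB}
Let $\mu\in\M_f(\Lambda)$.
\begin{enumerate}
\item If all exponents along $F$ are positive almost everywhere, then $h^F_\mu(f)=h_\mu(f|\eta)$ for every $\eta$ subordinate to $W^F$.
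\item If $\mu$ is ergodic and some exponent along $F$ is not positive, then $h^F_\mu(f)=h_\mu(f)$.
\end{enumerate}
\end{TheoremB}

In case (1), $h_\mu^F(f)$ is the Ledrappier--Young partial entropy along $W^F$, by Lemma \ref{l:basic}(c).

For $E=0$, Theorem A is the classical variational principle. For a partially hyperbolic $f$, take $\Lambda=M$, $F=E^u$, and the local unstable manifolds as plaques. Then $h_\mu^F(f)=h^u_\mu(f)$ by Theorem B(1). Also $P^F=P^u$, although \cite{HWZ} measures separation inside the leaves. Indeed, at the first time that two points of a small unstable disk are more than $\e$ apart in the leaf, their leaf distance is still small, hence comparable to their distance in $M$. So Theorem A contains \eqref{e:HWZ}.

\subsection{Disks of a given dimension}
Now let $f$ be any $C^\infty$ diffeomorphism, $1\le k\le\dim M$, and $Q=[0,1]^k$. Following \cite{Bu}, a \emph{$C^r$ $k$-disk} is a $C^r$ map $\sigma:Q\to M$, not necessarily an immersion. We identify it with its image when convenient. Let
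\[
W^u(x)=\Big\{y:\limsup_{n\to\infty}\frac1n\log d(f^{-n}x,f^{-n}y)<0\Big\}.
\]
For every invariant measure and almost every $x$, this is an injectively immersed $C^\infty$ manifold, possibly a point \cite{Ru}.

\begin{definition}
The \emph{$k$-dimensional pressure} is
\[
P^{(k)}(f,\varphi)=\sup\{P(f,\varphi,\sigma):\sigma\text{ is a $C^\infty$ $k$-disk}\}.
\]
For $\mu\in\M^e_f(M)$, let $h^{(k,r)}_\mu(f)$ be the supremum of $h(\lambda)$ over the decompositions $\lambda$ of $\mu$ such that $\lambda$-almost every $\nu$ is carried by the intersection of a $C^r$ $k$-disk with one unstable manifold. This is nonincreasing in $r$. The \emph{$k$-dimensional entropy of $\mu$} is $h^{(k)}_\mu(f)=\lim_{r\to\infty}h^{(k,r)}_\mu(f)$.
\end{definition}

Thus $P^{(k)}(f,0)=h^k_{\rm top}(f)$. By concavity, $0\le h^{(k)}_\mu(f)\le h^{(k,r)}_\mu(f)\le h_\mu(f)$. The conditional measures on the partitions of \cite{LY2} are admissible decompositions. So by Lemma \ref{l:basic}(c), $h^{(k)}_\mu(f)$ is at least the partial entropy along any strong unstable lamination of dimension at most $k$. In particular it equals $h_\mu(f)$ if $\mu$ has at most $k$ positive exponents, counted with multiplicity.

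\begin{TheoremC}
Let $f$ be a $C^\infty$ diffeomorphism of $M$. For every $k$ and every $\varphi\in C(M,\R)$,
\[
P^{(k)}(f,\varphi)=\max_{\mu\in\M^e_f(M)}\Big\{h^{(k)}_\mu(f)+\int\varphi\,d\mu\Big\}.
\]
If $\mu$ attains the maximum, then for $\mu$-almost every $x$ there is a $C^\infty$ $k$-disk $\sigma:Q\to W^u(x)$ with $P(f,\varphi,\sigma)=P^{(k)}(f,\varphi)$.
\end{TheoremC}

Taking $\varphi=0$ gives the statement conjectured in \cite{Bu}, with a maximum in place of the supremum.

\begin{CorollaryC1}
Let $f$ be a $C^\infty$ diffeomorphism, and let $Y\subset M$ have full measure for every invariant probability measure. Then $h^k_{\rm top}(f)$ is the maximum of the topological entropies of the $C^\infty$ $k$-disks contained in unstable manifolds of points of $Y$.
\end{CorollaryC1}

\section{Entropy of decompositions}\label{s:dec}

All probability spaces below are standard, and we identify measurable partitions with their $\sigma$-algebras. Let $x$ be a random point with invariant law $\mu$, and let $\G$ be a sub-$\sigma$-algebra. The conditional laws of $x$ given $\G$ form a decomposition $\lambda$ of $\mu$, and every decomposition arises in this way. We have $\int H_\nu(\gamma_0^{n-1})\,d\lambda=H(\gamma_0^{n-1}|\G)$. Put
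\[
h(\gamma|\G)=\limsup_{n\to\infty}\frac1nH(\gamma_0^{n-1}|\G).
\]

Suppose that $\G$ is increasing for an invertible measure-preserving map $T$, and that $\gamma\le\G$ is finite. Since $\G\vee T^{-1}\gamma\vee\dots\vee T^{-i}\gamma\le T^{-i}\G$, the chain rule gives
\begin{equation}\label{e:chain}
H\Big(\bigvee_{i=1}^nT^{-i}\gamma\,\Big|\,\G\Big)\ge nH(T^{-1}\gamma|\G).
\end{equation}

\subsection{Conditioning}

\begin{lemma}\label{l:basic}
Let $\gamma,\gamma'$ be finite partitions and $\eta,\xi$ measurable partitions of $M$.
\begin{enumerate}
\item[(a)] $h(\gamma|\G)\le h(\gamma'|\G)+H_\mu(\gamma|\gamma')$.
\item[(b)] If almost every conditional law of $x$ given $\G$ is carried by countably many atoms of $\eta$, then $h(\gamma|\G\vee\eta)=h(\gamma|\G)$.
\item[(c)] If $\xi$ is increasing and $\bigvee_{n\ge0}f^{-n}\xi$ is the partition into points, then $h_\mu(f|\xi)=H_\mu(f^{-1}\xi|\xi)$.
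\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from subadditivity and the invariance of $\mu$.

For (b), fix a conditional law $\nu$. Choose $l$ atoms of $\eta$ of total $\nu$-measure at least $1-t$, and compare $\eta$ with the partition into these atoms and their complement. This gives
\[
0\le H_\nu(\gamma_0^{n-1})-H_\nu(\gamma_0^{n-1}|\eta)\le\log(l+1)+tn\log\#\gamma.
\]
So the difference is $o(n)$. It is also at most $n\log\#\gamma$, and we conclude by dominated convergence.

In (c), the inequality $\ge$ follows from \eqref{e:chain} by letting $\gamma$ increase to $\xi$. If $\gamma\le f^{-l}\xi$, then
$H_\mu(\gamma_0^{n-1}|\xi)\le(n+l)H_\mu(f^{-1}\xi|\xi)$.
Such partitions approximate every finite partition, so (a) gives the inequality $\le$.
\end{proof}

The next lemma says that conditioning on an increasing $\sigma$-algebra which carries all of its own entropy costs nothing.

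\begin{lemma}\label{l:super}
Let $T$ be an invertible probability-preserving map, and let $\G,\HH$ be increasing $\sigma$-algebras. Suppose that $h(T,\kappa)\le h<\infty$ for every finite partition $\kappa\le\HH$. Then, for finite partitions $\alpha\le\G$ and $\gamma\le\HH$,
\[
H(T^{-1}(\alpha\vee\gamma)|\G\vee\HH)\ge H(T^{-1}\alpha|\G)+H(T^{-1}\gamma|\HH)-h.
\]
\end{lemma}

\begin{proof}
Take finite partitions with $\alpha\le\beta\le\G$ and $\gamma\le\kappa\le\HH$. Write $\beta_1=T^{-1}\beta$ and $\beta^-=\bigvee_{i\ge0}T^i\beta$, and similarly for the other partitions. Then
\begin{align*}
h(T,\beta)&\le h(T,\beta\vee\kappa)=H(\beta_1\vee\kappa_1|\beta^-\vee\kappa^-)\\
&\le H(\alpha_1\vee\gamma_1|\beta^-\vee\kappa^-)+H(\beta_1|\alpha_1\vee\beta^-)+H(\kappa_1|\gamma_1\vee\kappa^-)\\
&=H(\alpha_1\vee\gamma_1|\beta^-\vee\kappa^-)+h(T,\beta)-H(\alpha_1|\beta^-)+h(T,\kappa)-H(\gamma_1|\kappa^-).
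\end{align*}
Cancel $h(T,\beta)$ and use $h(T,\kappa)\le h$. Now let $\beta$ increase to $\G$ and $\kappa$ to $\HH$. Since $\G$ and $\HH$ are increasing, $\beta^-$ increases to $\G$ and $\kappa^-$ to $\HH$. Martingale convergence finishes the proof.
\end{proof}

\subsection{Comparison with pressure}

\begin{proposition}\label{p:easy}
For every decomposition $\lambda$ of $\mu\in\M_f(M)$,
\[
h(\lambda)+\int\varphi\,d\mu\le\int P(f,\varphi,\supp\nu)\,d\lambda(\nu).
\]
\end{proposition}

\begin{proof}
The function $\nu\mapsto Z_n(\supp\nu,\e)$ is lower semicontinuous, so the integrand is Borel. Fix a finite partition $\gamma=\{A_1,\dots,A_l\}$ and $t>0$. Put
\[
\psi(p)=-p\log p-(1-p)\log(1-p)+p\log l,
\]
a concave function on $[0,1]$. Choose compact sets $C_j\subset A_j$ such that $B=M\setminus\bigcup C_j$ satisfies $\psi(\mu(B))<t$. Choose $\e$ less than half of the distances between the $C_j$, and such that $d(x,y)\le\e$ implies $|\varphi(x)-\varphi(y)|<t$.

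Given $\nu$ and $n$, take a maximal $(n,\e)$-separated set $\Gamma\subset\supp\nu$ and a Borel map $q:\supp\nu\to\Gamma$ with $d_n(y,q(y))\le\e$. If $0\le i<n$ and $f^iy\notin B$, then $q(y)$ determines $\gamma(f^iy)$. Hence $H_\nu(f^{-i}\gamma|q)\le\psi(\nu(f^{-i}B))$. By Jensen's inequality,
\[
H_\nu(q)+\int S_n\varphi\circ q\,d\nu\le\log\sum_{y\in\Gamma}e^{S_n\varphi(y)}.
\]
Therefore
\[
H_\nu(\gamma_0^{n-1})+\int S_n\varphi\,d\nu\le\log Z_n(\supp\nu,\e)+nt+\sum_{i<n}\psi(\nu(f^{-i}B)).
\]
Integrating in $\nu$, and using the concavity of $\psi$ and the invariance of $\mu$, we get
\[
\frac1n\int H_\nu(\gamma_0^{n-1})\,d\lambda+\int\varphi\,d\mu\le\int\frac1n\log Z_n(\supp\nu,\e)\,d\lambda+2t.
\]
The last integrand is bounded uniformly in $n$ and $\nu$. Apply the reverse Fatou lemma, then let $t\to0$ and take the supremum over $\gamma$.
\end{proof}

\section{Stationary processes of disks}\label{s:proc}

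Let $g$ be a homeomorphism of a compact metric space $X$. Let $\K$ be a family of nonempty compact subsets of $X$, and $\overline\K$ its closure in the Hausdorff metric. We assume that for some $\rho>0$ and $N\ge1$:
\begin{enumerate}
\item[(K)] if $K\in\K$ and $A\subset X$ is closed with $\diam A\le\rho$, then $g(K)\cap A$ is covered by at most $N$ members of $\K$.
\end{enumerate}
Given a finite partition $\alpha$, regarded as a finite discrete set, consider the compact space $\Omega=X\times(\alpha\times\overline\K)^{\mathbb Z}$ and its homeomorphism
\[
T\big(x,(a_i,K_i)_i\big)=\big(gx,(a_{i+1},K_{i+1})_i\big).
\]
Let $\G$ be the increasing $\sigma$-algebra generated by $(a_i,K_i)_{i\le0}$.

\begin{proposition}\label{p:proc}
Let $\nu_j$ be finitely supported probability measures, each carried by a member of $\K$. Suppose that $n_j\to\infty$ and $\frac1{n_j}\sum_{i<n_j}g^i_*\nu_j\to\mu$. Let $\alpha$ be a finite Borel partition with $\diam\alpha\le\rho$ and $\mu(\partial\alpha)=0$. Then there is a $T$-invariant probability measure $\hat\mu$ on $\Omega$, with ergodic decomposition $\hat\mu=\int_0^1\hat\mu_t\,dt$, such that:
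\begin{enumerate}
\item the coordinate $x$ has law $\mu$, and almost surely $g^ix\in a_i\cap K_i$ for all $i\in\mathbb Z$;
\item $\displaystyle\int_0^1H_{\hat\mu_t}(a_1|\G)\,dt\ge\limsup_{j\to\infty}\frac1{n_j}H_{\nu_j}\Big(\bigvee_{i<n_j}g^{-i}\alpha\Big)-\log N$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $K\in\K$ and $A\in\alpha$, fix a list of at most $N$ members of $\K$ covering $g(K)\cap\overline A$. Fix $j$. For $y\in\supp\nu_j$ and $i\ge0$, let $a_i(y)=\alpha(g^iy)$. Let $K_0(y)$ be one fixed member of $\K$ carrying $\nu_j$. For $i\ge1$, let $K_i(y)$ be the first set containing $g^iy$ in the list attached to $(K_{i-1}(y),a_i(y))$, and let $b_i(y)\le N$ be its position in that list. For $i<0$ let $(a_i,K_i)$ be constant. Let $\hat\nu_j$ be the law of the resulting point of $\Omega$, and put $\hat\mu_j=\frac1{n_j}\sum_{i<n_j}T^i_*\hat\nu_j$.

The sets $K_0,\dots,K_i$ are determined by $a_0,\dots,a_i$ and $b_1,\dots,b_i$. Thus the chain rule gives
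\begin{align*}
H_{\nu_j}(a_0,\dots,a_{n_j})
&\le\log\#\alpha+\sum_{i<n_j}\big(H_{\nu_j}(a_{i+1}|a_0,\dots,a_i,b_1,\dots,b_i)+\log N\big)\\
&\le\log\#\alpha+n_j\log N+\sum_{i<n_j}H_{T^i_*\hat\nu_j}(a_1|\G).
\end{align*}
For any probability measure $\hat\nu$ on $\Omega$,
\[
H_{\hat\nu}(a_1|\G)=\inf_p\int-\log p_{a_1}\big((a_i,K_i)_{i\le0}\big)\,d\hat\nu,
\]
where $p=(p_A)_{A\in\alpha}$ ranges over the strictly positive probability vectors that depend continuously on $(a_i,K_i)_{i\le0}$. So $H_{\hat\nu}(a_1|\G)$ is concave and upper semicontinuous in $\hat\nu$. By concavity, the last sum above is at most $n_jH_{\hat\mu_j}(a_1|\G)$.

Take a subsequence that realizes the upper limit in (2) and along which $\hat\mu_j\to\hat\mu$. Then $\hat\mu$ is invariant. By semicontinuity, $H_{\hat\mu}(a_1|\G)$ is at least the right side of (2). The closed condition $x\in\overline{a_0}\cap K_0$ holds almost surely for each $\hat\mu_j$, hence for $\hat\mu$. Together with $\mu(\partial\alpha)=0$ and invariance, this gives (1).

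Finally, the law of the process $(a_i,K_i)_i$ under the ergodic component of a point can be recovered from backward Birkhoff averages of continuous functions of finitely many coordinates. It is therefore $\G$-measurable. The quantity $H_{\hat\mu_t}(a_1|\G)$ depends only on this law. Conditioning on it gives $H_{\hat\mu}(a_1|\G)=\int H_{\hat\mu_t}(a_1|\G)\,dt$.
\end{proof}

We shall apply this to the usual weighted measures. For a finite set $\Gamma$ and $n\ge1$, let $\nu_{\Gamma,n}$ be the probability measure on $\Gamma$ with weights proportional to $e^{S_n\varphi(y)}$. Writing $H$ for the Shannon entropy of the weights, we have
\begin{equation}\label{e:gibbs}
H(\nu_{\Gamma,n})+\int S_n\varphi\,d\nu_{\Gamma,n}=\log\sum_{y\in\Gamma}e^{S_n\varphi(y)}.
\end{equation}

\section{The variational principle for dominated splittings}\label{s:dom}

\subsection{The partitions $\alpha^F$}
Write $x_i=f^ix$. For fixed $p$ and $v=\exp_x^{-1}y$, we have $\exp_{x_p}^{-1}y_p=D_xf^p(v)+o(|v|)$, uniformly in $x$. This, domination, and the continuity of the splitting give the four estimates below. In each of them the first argument of $s$ lies in $\Lambda$, and the points are close enough to one another in terms of the other constants. Fix $\chi'\in(\chi,1)$.

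\begin{enumerate}
\item[(S1)] Let $\theta\in(0,1)$. If $s(x,y)\le1/\theta$, then $s(x_1,y_1)\le\chi'\max\{s(x,y),\theta\}$.
\item[(S2)] Let $p\ge1$ and $c>0$, and let $\theta$ be small enough. Then
\begin{align*}
s(x,y)\le\theta&\ \Longrightarrow\ d(x_p,y_p)\ge e^{-c}\|Df^p|_{F_x}\|_{\min}\,d(x,y),\\
s(x,y)\ge1/\theta&\ \Longrightarrow\ d(x_p,y_p)\le e^{c}\|Df^p|_{E_x}\|\,d(x,y).
\end{align*}
\item[(S3)] If $s(x,y)\le1/2$ and $y\in\Lambda$, then $s(y,x)\le1$.
\item[(S4)] Let $\theta$ be small enough. If $s(x,y)\le\theta$, $s(x,z)\le\theta$ and $s(y,z)>1$, then $d(x,z)\le2d(x,y)$.
\end{enumerate}
To check (S4), let $v=\exp_x^{-1}y$, $w=\exp_x^{-1}z$ and $u=w-v$. The condition $s(y,z)>1$ gives $|u^F|\le2|u^E|$. So $|u|\le3\theta(|v^F|+|w^F|)\le\frac13(|v|+|w|)$, and $|w|\le2|v|$.

Iterating (S1) forward gives a dichotomy:
\begin{enumerate}
\item[(D)] Given $\theta\in(0,1)$, let $\e$ be small, and suppose that $d(x_{-i},y_{-i})\le\e$ for all $i\ge0$. Then either $s(x_{-i},y_{-i})\le\theta$ for all $i\ge0$, or $s(x_{-i},y_{-i})>1/\theta$ for all large $i$.
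\end{enumerate}
For $x\in\Lambda$ and $y\in M$, write $x\sim_\e y$ if $d(x_{-i},y_{-i})\le\e$ and $s(x_{-i},y_{-i})\le1$ for all $i\ge0$. In that case the first alternative of (D) holds.

\begin{lemma}\label{l:rel}
For all small $\e$, and for $x,y\in\Lambda$ with $x\sim_\e y$:
\begin{enumerate}
\item[(a)] $y\sim_\e x$;
\item[(b)] if $z\in M$ and $x\sim_\e z$, then $y\sim_{2\e}z$;
\item[(c)] $y\in\W(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $E\ne0$. Choose $c>0$ with $\chi e^{3c}<1$, and choose $\theta\le1/2$ as in (S4) and in (S2) with $p=1$. Part (a) follows from (D) and (S3).

Suppose that (b) fails. Then $y\ne z$, and $s(y_{-i},z_{-i})>1/\theta$ for all large $i$. Put
\[
m_i=\|Df|_{F_{x_{-i}}}\|_{\min},\qquad \Delta_i=d(x_{-i},y_{-i})+d(x_{-i},z_{-i}).
\]
For small $\e$ we have $\|Df|_{E_{y_{-i}}}\|\le e^c\chi m_i$. So (S2) gives, for large $i$,
\[
d(y_{-i+1},z_{-i+1})\le e^{2c}\chi m_i\,d(y_{-i},z_{-i}),\qquad \Delta_{i-1}\ge e^{-c}m_i\Delta_i.
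\]
Hence $d(y_{-i},z_{-i})/\Delta_i\to\infty$, which contradicts the triangle inequality.

For (c), let $z\in\W(x)$ be the point such that $\exp_x^{-1}z$ and $\exp_x^{-1}y$ have the same $F$-component. Suppose that $z\ne y$. Then $s(y,z)>1$. We claim that for all $i\ge0$,
\[
z_{-i}\in\W(x_{-i},2\e)\quad\text{and}\quad s(y_{-i},z_{-i})>1.
\]
Points of a plaque at distance $O(\e)$ from its center have slope at most $\theta$ from the center. So (S4) gives the claim for $i=0$. If the claim holds for $i$, then $z_{-i-1}$ lies in $\W(x_{-i-1})$ at distance $O(\e)$ from $x_{-i-1}$. Also $s(y_{-i-1},z_{-i-1})>1$ by (S1). Now (S4) gives the claim for $i+1$. It follows that $x\sim_{2\e}z$. By (b), $y\sim_{4\e}z$, which contradicts $s(y,z)>1$.
\end{proof}

Fix $\e_0$ such that Lemma \ref{l:rel} holds at scale $\e_0$, and such that (S1) holds at that scale with $\theta=1/2$.

\begin{lemma}\label{l:part}
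Let $\mu\in\M_f(\Lambda)$ and $\diam\alpha\le\e_0$. Then $\alpha^F$ is a measurable partition of $\Lambda$ with $\alpha^F(x)\subset\W(x)$ and $f^{-1}\alpha^F=\alpha^F\vee f^{-1}\alpha$. Moreover
\begin{equation}\label{e:rate}
h(\alpha|\alpha^F)=H_\mu(f^{-1}\alpha|\alpha^F),
\end{equation}
and this quantity does not decrease when $\alpha$ is refined.
\end{lemma}

\begin{proof}
By Lemma \ref{l:rel}, $\alpha^F$ is a partition and its atoms lie in plaques. Each atom is relatively closed in an atom of $\alpha^-$. For $U$ in a countable basis of $\Lambda$, the set $\{x:\alpha^F(x)\cap U\ne\emptyset\}$ is analytic, hence $\mu$-measurable, and it is a union of atoms. These sets and the cylinders of $\alpha^-$ separate the atoms. So $\alpha^F$ is measurable.

The identity $f^{-1}\alpha^F=\alpha^F\vee f^{-1}\alpha$ follows from (S1). It gives $H_\mu(\alpha_1^n|\alpha^F)=nH_\mu(f^{-1}\alpha|\alpha^F)$, and hence \eqref{e:rate}. If $\gamma\ge\alpha$, then $\gamma^F=\alpha^F\vee\gamma^-$. Lemma \ref{l:super}, with $\G=\alpha^F$, $\HH=\gamma^-$ and $h=h_\mu(f,\gamma)=H_\mu(f^{-1}\gamma|\gamma^-)$, gives the monotonicity.
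\end{proof}

\subsection{Proof of the variational principle}

\begin{proof}[Proof of Theorem A]
Let $\K$ be the family of nonempty compact sets $K\subset\Lambda$ of diameter at most $\e_0$ such that $s(y,z)\le1$ for all $y,z\in K$. It is closed. By (S1) it satisfies (K) with $X=\Lambda$, $g=f$, $\rho=\e_0$ and $N=1$. Put
\[
\overline P(\e)=\limsup_{n\to\infty}\frac1n\log\sup_{K\in\K}Z_n(K,\e).
\]
For $0<\delta\le\e_0/2$, every set $\W(x,\delta)\cap\Lambda$ belongs to $\K$. So all assertions follow from the two inequalities
\begin{align}
h^F_\mu(f)+\int\varphi\,d\mu&\le\sup_{x\in\Lambda}P(f,\varphi,\W(x,\delta)\cap\Lambda)&&(\mu\in\M_f(\Lambda)),\label{e:A1}\\
\overline P(\e)&\le\sup_{\mu\in\M_f^e(\Lambda)}\Big\{h^F_\mu(f)+\int\varphi\,d\mu\Big\}&&(\e>0).\label{e:A2}
\end{align}

Let $\diam\alpha\le\e_0$. An atom of $\alpha^F$ lies in $\W(y)$ for each of its points $y$. It is therefore covered by finitely many compact sets $\W(y,\delta)\cap\Lambda$, and so is its closure. Apply Proposition \ref{p:easy} to the conditional measures on $\alpha^F$. With \eqref{e:rate}, this proves \eqref{e:A1}.

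For \eqref{e:A2}, choose $n_j\to\infty$ and $(n_j,\e)$-separated sets $\Gamma_j$, each contained in a member of $\K$, such that
\[
\frac1{n_j}\log\sum_{y\in\Gamma_j}e^{S_{n_j}\varphi(y)}\longrightarrow\overline P(\e).
\]
Put $\nu_j=\nu_{\Gamma_j,n_j}$. We may assume that $\frac1{n_j}\sum_{i<n_j}f^i_*\nu_j$ converges to some $\mu$. Choose $\alpha$ with $\diam\alpha<\min\{\e,\e_0\}$ and $\mu(\partial\alpha)=0$. Each atom of $\alpha_0^{n_j-1}$ contains at most one point of $\Gamma_j$. Let $\mu_t$ be the law of $x$ under the measure $\hat\mu_t$ of Proposition \ref{p:proc}. That proposition and \eqref{e:gibbs} give
\[
\int_0^1\Big(H_{\hat\mu_t}(a_1|\G)+\int\varphi\,d\mu_t\Big)dt\ge\overline P(\e).
\]
Choose $t$ such that the integrand is at least $\overline P(\e)$, the measure $\hat\mu_t$ is ergodic, and $f^ix\in a_i\cap K_i$ for all $i$, $\hat\mu_t$-almost surely. The set
\[
\{y\in\Lambda:f^iy\in a_i\cap K_i\text{ for all }i\le0\}
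\]
is determined by $\G$, contains $x$, and lies in one atom of $\alpha^F$. So the lift of $\alpha^F$ to $\Omega$ is $\G$-measurable modulo null sets. Hence
\[
h^F_{\mu_t}(f)\ge H_{\mu_t}(f^{-1}\alpha|\alpha^F)\ge H_{\hat\mu_t}(a_1|\G).
\]
Since $\mu_t$ is ergodic, \eqref{e:A2} follows.
\end{proof}

\subsection{Identification of the entropy}

\begin{proof}[Proof of Theorem B]
(1) Let $\diam\alpha\le\e_0$. For almost every $x$ and small $\delta=\delta(x)$, we have $\alpha^F(x)\cap B(x,\delta)\subset\W(x,\delta)\subset\eta(x)$. By separability, almost every conditional measure on $\alpha^F$ is carried by countably many atoms of $\eta$. By \eqref{e:rate} and Lemma \ref{l:basic}(b),
\[
H_\mu(f^{-1}\alpha|\alpha^F)=h(\alpha|\alpha^F\vee\eta)\le h(\alpha|\eta)\le h_\mu(f|\eta).
\]

For the converse, take $\alpha$ of diameter at most $\e_0$ such that the $t$-neighborhood of $\partial\alpha$ has measure $O(t)$. Such partitions exist with arbitrarily small diameter: use finitely many balls, each with a radius at which the measure of the ball is a differentiable function of the radius. By the Borel--Cantelli lemma, almost every $x$ satisfies $d(x_{-i},\partial\alpha)>i^{-2}$ for all large $i$, and $x_{-i}\notin\partial\alpha$ for all $i$. The backward images of $\W(x,\delta(x))$ lie in plaques and shrink exponentially. So $\W(x,\delta)\cap\Lambda\subset\alpha^F(x)$ for small $\delta$.

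Since $W^F(x)$ is second countable, almost every conditional measure on $\eta$ is carried by countably many atoms of $\alpha^F$. Hence
\[
h(\alpha|\eta)=h(\alpha|\eta\vee\alpha^F)\le h(\alpha|\alpha^F)\le h^F_\mu(f).
\]
For any finite $\gamma$, we have $H_\mu(\gamma|\alpha)\to0$ as $\diam\alpha\to0$. Lemma \ref{l:basic}(a) now gives $h_\mu(f|\eta)\le h^F_\mu(f)$.

(2) It suffices to show that $\alpha^F=\alpha^-$ modulo null sets when $\diam\alpha$ is small, because then $H_\mu(f^{-1}\alpha|\alpha^F)=h_\mu(f,\alpha)$. This is clear if $E=0$. Otherwise domination implies that all exponents along $E$ are negative. Choose $p$ such that $\psi=1+\log\|Df^p|_E\|$ has negative integral. Take $\theta$ from (S2) with $c=1$, and let $\diam\alpha$ be small enough for (S2) and (D).

Let $x$ satisfy $\sum_{i\le n}\psi(x_{-i})\to-\infty$, which holds almost everywhere. Suppose that $y\in\Lambda\cap\alpha^-(x)\setminus\alpha^F(x)$. The second alternative of (D) holds. So the numbers $u_i=\log d(x_{-i},y_{-i})$ satisfy $u_i-u_{i-p}\ge-\psi(x_{-i})$ for all large $i$. Summing over $i$ shows that $u_n+\dots+u_{n-p+1}\to+\infty$. This is impossible, since the $u_i$ are bounded above.
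\end{proof}

\section{The variational principle for $k$-dimensional pressure}\label{s:smooth}

In this section $f$ is $C^\infty$. We embed $M$ in some $\R^\ell$ and use the induced Riemannian metric.

\subsection{Tools from smooth ergodic theory}
We use three known results.

\smallskip\noindent
\textbf{(LY)} (Ledrappier--Young \cite[Sections 3 and 5]{LY1}.) Let $\mu$ be ergodic for a $C^\infty$ diffeomorphism $g$ of $M$. There is an increasing measurable partition $\xi$, subordinate to $W^u$, such that $\xi(x)$ is relatively compact in the manifold $W^u(x)$ for almost every $x$, and $H_\mu(g^{-1}\xi|\xi)=h_\mu(g)$. If $\mu$ has no positive exponent, $\xi$ is the partition into points.

\smallskip\noindent
\textbf{(Y)} (Yomdin \cite{Yo}, Gromov \cite[Section 3]{Gr}.) There is $C=C(r,k,\ell)$ with the following property. Let $\zeta:Q\to\R^\ell$ be $C^r$ with $\|D^r\zeta\|\le A$, where $A\ge1$, and let $B$ be a closed unit ball. Then $\zeta^{-1}(B)$ is covered by the images of at most $CA^{k/r}$ maps $\psi:Q\to Q$ of class $C^r$ such that $\|D^s(\zeta\circ\psi)\|\le1$ for $1\le s\le r$.

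\smallskip\noindent
\textbf{(B)} (Buzzi \cite{Bu97}.) Let $R_n(\rho,\e)$ be the largest cardinality of an $(n,\e)$-separated set of $d_n$-diameter at most $\rho$. Then
\[
h^*(\rho):=\sup_{\e>0}\limsup_{n\to\infty}\frac1n\log R_n(\rho,\e)\longrightarrow0\qquad\text{as }\rho\to0.
\]

Let $\D(r,\rho)$ be the family of $C^r$ $k$-disks in $M$ with $\|D^s\sigma\|\le\rho$ for $1\le s\le r$. By the Arzel\`a--Ascoli theorem, a Hausdorff limit of members of $\D(r+1,\rho)$ is a $C^r$ $k$-disk.

\begin{lemma}\label{l:yomdin}
Given $r,m\ge1$, for all small $\rho$ the family $\D(r,\rho)$ satisfies \textup{(K)} with $g=f^m$ and $N\le C(r,k,\ell)(2L^m)^{k/r}$.
\end{lemma}

\begin{proof}
Extend $f^m$ to a neighborhood of $M$ by composing with the nearest-point projection. The derivative of this extension has norm at most $L^m$ on $M$. For $\sigma\in\D(r,\rho)$, the chain rule gives
\[
\|D^r(f^m\circ\sigma)\|\le L^m\rho+O(\rho^2)\le2L^m\rho,
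\]
where the implied constant depends only on $f$, $m$ and $r$. Apply (Y) to $\zeta=\rho^{-1}f^m\circ\sigma$.
\end{proof}

\subsection{From measures to smooth disks}
The use of Taylor polynomials in the next lemma is taken from Yomdin's theory; compare \cite{Bu}.

\begin{lemma}\label{l:smooth}
Let $W\subset M$ be an injectively immersed $C^\infty$ manifold. In the topology of $W$, let $B$ be a compact set and $B'$ a compact neighborhood of $B$.
\begin{enumerate}
\item[(a)] If $Y\subset B$ lies in a $C^r$ $k$-disk and $c<P(f,\varphi,Y)-\frac kr\log L$, then there is a $C^\infty$ disk $\sigma:Q\to B'$ with $P(f,\varphi,\sigma)>c$.
\item[(b)] For any $C^\infty$ disks $\sigma_i:Q\to B$, there is a $C^\infty$ disk $\sigma:Q\to B'$ with $P(f,\varphi,\sigma)\ge\limsup_iP(f,\varphi,\sigma_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show how to place infinitely many small disks in a single one. Suppose that smooth maps $\zeta_i:Q\to\R^\ell$ converge in the $C^\infty$ topology to a constant $y\in B$. Take a smooth retraction $\pi$ of a neighborhood of $y$ in $\R^\ell$ onto a neighborhood of $y$ in $W$ contained in $B'$. The topologies of $W$ and $\R^\ell$ agree on the compact set $B$. So $\pi$ fixes all points of $B$ that are close enough to $y$.

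Choose disjoint closed intervals $I_j\subset(0,1)$ converging to $\{0\}$. Choose smooth functions $b_j,c_j:[0,1]\to[0,1]$ such that $b_j$ is supported in $I_j$ and $c_j$ maps $\{b_j=1\}$ onto $[0,1]$. For $(s,s')\in[0,1]\times[0,1]^{k-1}$, put
\[
\zeta(s,s')=y+\sum_jb_j(s)\big(\zeta_{i_j}(c_j(s),s')-y\big).
\]
If $i_j$ increases fast enough, then the $j$th term has $C^j$ norm at most $2^{-j}$, and $\zeta$ takes values in the domain of $\pi$. Thus $\sigma=\pi\circ\zeta$ is a $C^\infty$ disk in $B'$ that contains $\pi\zeta_i(Q)$ for infinitely many $i$.

(a) Let $Y\subset\sigma_0(Q)$ with $\sigma_0$ of class $C^r$. Choose $\e$ such that
\[
\limsup_{n\to\infty}\frac1n\log Z_n(Y,\e)>c+\frac kr\log L.
\]
Put $l_n=\lceil(nL^n)^{1/r}\rceil$, and cut $Q$ into $l_n^k$ equal cubes. For one of them, say $Q_n$, the set $Y_n=Y\cap\sigma_0(Q_n)$ satisfies $Z_n(Y_n,\e)\ge l_n^{-k}Z_n(Y,\e)$. Let $\zeta_n$ be the Taylor polynomial of degree $r$ of $\sigma_0$ at the center of $Q_n$, composed with the homothety $Q\to Q_n$. Its derivatives of positive order are $O(1/l_n)$. Every point of $Y_n$ is within $O(l_n^{-r})=O(L^{-n}/n)$ of $\zeta_n(Q)$.

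Pass to a subsequence that realizes the upper limit and along which $\zeta_n$ converges to a constant $y\in B$. Construct $\sigma$ as above. The map $\pi$ is Lipschitz near $y$ and fixes $Y_n$ for large $n$. So, for infinitely many $n$ in the subsequence, every point of $Y_n$ is within $O(L^{-n}/n)$ of $\sigma(Q)$, hence within $d_n$-distance $O(1/n)$ of it. For these $n$,
\[
Z_n(\sigma(Q),\e/2)\ge e^{-o(n)}\,l_n^{-k}Z_n(Y,\e).
\]
This gives $P(f,\varphi,\sigma)>c$.

(b) The pressure of a finite union is the maximum over the pieces. Replacing $\sigma_i$ by its rescaled restriction to a suitable small cube, we may thus assume that $\sigma_i\in\D(i,1/i)$ without changing its pressure. Pass to a subsequence that realizes the upper limit and converges to a constant, and apply the construction with $\zeta_i=\sigma_i$.
\end{proof}

\begin{proposition}\label{p:lower}
Let $\mu$ be ergodic. For every $r$,
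\begin{equation}\label{e:lower}
h^{(k,r)}_\mu(f)+\int\varphi\,d\mu\le P^{(k)}(f,\varphi)+\frac kr\log L.
\end{equation}
For $\mu$-almost every $x$, there is a $C^\infty$ $k$-disk $\sigma:Q\to W^u(x)$ with
\[
P(f,\varphi,\sigma)\ge h^{(k)}_\mu(f)+\int\varphi\,d\mu.
\]
\end{proposition}

\begin{proof}
Take $\xi$ from (LY), and let $B(x)$ be the closure of $\xi(x)$ in $W^u(x)$, a compact set. Fix $r$ and $c<h^{(k,r)}_\mu(f)+\int\varphi\,d\mu$. Let $G$ be the set of points $x$ such that $B(x)$ contains a set $Y$ which lies in a $C^r$ $k$-disk and has $P(f,\varphi,Y)>c$. We claim that $G$ has full measure.

Choose a decomposition $\lambda$, admissible for $h^{(k,r)}_\mu(f)$, with $h(\lambda)+\int\varphi\,d\mu>c$. Almost every $\nu$ is carried by one unstable manifold. Since $\xi$ is subordinate to $W^u$, it is then carried by countably many atoms of $\xi$. By Lemma \ref{l:basic}(b), we may condition on $\xi$ without changing $h(\lambda)$. So we may assume that almost every $\nu$ is carried by one atom of $\xi$.

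By Proposition \ref{p:easy}, the measures $\nu$ with $P(f,\varphi,\supp\nu)>c$ have positive $\lambda$-measure. For almost every such $\nu$ and $\nu$-almost every $x$, the set $\supp\nu$ lies in $B(x)$ and in a $C^r$ disk. So $G$ contains the projection of a Borel set of pairs $(\nu,x)$ of positive measure. This projection is analytic and has positive $\mu$-measure. Since $\xi$ is increasing, $f^{-1}B(x)\subset B(f^{-1}x)$ on an invariant set of full measure, and there $f^{-1}G\subset G$. Ergodicity proves the claim.

Lemma \ref{l:smooth}(a) now gives \eqref{e:lower}. Next, apply the claim for every $r$, with $c=h^{(k)}_\mu(f)+\int\varphi\,d\mu-1/r$. For almost every $x$, Lemma \ref{l:smooth}(a) gives $C^\infty$ disks $\sigma_r$, all in one compact neighborhood of $B(x)$ in $W^u(x)$, such that
\[
\limsup_{r\to\infty}P(f,\varphi,\sigma_r)\ge h^{(k)}_\mu(f)+\int\varphi\,d\mu.
\]
Apply Lemma \ref{l:smooth}(b) to these disks, taking that neighborhood as $B$.
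\end{proof}

\subsection{Proof of the variational principle}

\begin{proof}[Proof of Theorem C]
Write $P=P^{(k)}(f,\varphi)$. By Proposition \ref{p:lower}, it remains only to find an ergodic measure $\omega$ with $h^{(k)}_\omega(f)+\int\varphi\,d\omega\ge P$.

\smallskip\noindent\emph{Step 1: a limit measure.}
By subdividing disks, choose $\sigma_j\in\D(j,1/j)$ with $P(f,\varphi,\sigma_j)>P-1/j$. Choose $\e_j>0$ with $\limsup_n\frac1n\log Z_n(\sigma_j,\e_j)>P-1/j$. Then choose $n_j\ge j$ and an $(n_j,\e_j)$-separated set $\Gamma_j\subset\sigma_j(Q)$ such that
\begin{equation}\label{e:choice}
\begin{gathered}
\frac1{n_j}\log\sum_{y\in\Gamma_j}e^{S_{n_j}\varphi(y)}>P-\frac1j,\\
\frac1{n_j}\log R_{n_j}(1/l,\e_j)\le h^*(1/l)+\frac1j\quad\text{for }1\le l\le j.
\end{gathered}
\end{equation}
Put $\nu_j=\nu_{\Gamma_j,n_j}$. After passing to a subsequence, $\frac1{n_j}\sum_{i<n_j}f^i_*\nu_j$ converges to an invariant measure $\mu$. Let $\mu=\int\omega\,d\tau(\omega)$ be its ergodic decomposition. We shall prove the following.

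\smallskip\noindent\textbf{Claim.} \emph{Let $\delta\in(0,1)$, and let $r$ satisfy $\frac kr\log L<\delta$. Then}
\[
h^{(k,r)}_\omega(f)+\int\varphi\,d\omega\ge P-2\sqrt\delta
\]
\emph{for all $\omega$ outside a set of $\tau$-measure at most $2\sqrt\delta$.}

\smallskip
Apply the claim with $\delta=4^{-i}$ and $r=r_i\to\infty$. By the Borel--Cantelli lemma, $\tau$-almost every $\omega$ satisfies $h^{(k)}_\omega(f)+\int\varphi\,d\omega\ge P$. So the claim implies the theorem.

\smallskip\noindent\emph{Step 2: the process of disks.}
Fix $\delta$ and $r$ as in the claim. By Lemma \ref{l:yomdin} and (B), we can choose first $m$ and then $\rho=1/l$ so that $\K=\D(r+1,\rho)$ satisfies (K) for $g=f^m$, with
\[
\frac1m\log N<\delta\qquad\text{and}\qquad h^*(\rho)<\delta.
\]
For large $j$ we have $\sigma_j\in\K$. Put $q_j=\lceil n_j/m\rceil$. Along a further subsequence, $\frac1{q_j}\sum_{i<q_j}g^i_*\nu_j$ converges to a measure $\mu'$, and $\frac1m\sum_{i<m}f^i_*\mu'=\mu$.

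Choose a finite partition $\alpha$ with $\mu'(\partial\alpha)=0$ such that $\diam f^iA\le\rho$ for all $A\in\alpha$ and $0\le i<m$. Each atom of $\bigvee_{i<q_j}g^{-i}\alpha$ contains at most $R_{n_j}(\rho,\e_j)$ points of $\Gamma_j$. By \eqref{e:gibbs} and \eqref{e:choice},
\[
\liminf_{j\to\infty}\frac1{n_j}H_{\nu_j}\Big(\bigvee_{i<q_j}g^{-i}\alpha\Big)\ge P-\int\varphi\,d\mu-\delta.
\]

Let $\hat\mu=\int\hat\mu_t\,dt$ be given by Proposition \ref{p:proc} for $g$ and the times $q_j$. Let $\mu_t$ be the law of $x$ under $\hat\mu_t$, and put $\omega_t=\frac1m\sum_{i<m}f^i_*\mu_t$. For almost every $t$, the measure $\mu_t$ is $g$-ergodic and $\omega_t$ is $f$-ergodic. Since $\int\omega_t\,dt=\mu$, uniqueness of the ergodic decomposition shows that $\omega_t$ has law $\tau$. Setting
\[
\Phi(t)=\frac1mH_{\hat\mu_t}(a_1|\G)+\int\varphi\,d\omega_t,
\]
we obtain
\begin{equation}\label{e:mean}
\int_0^1\Phi(t)\,dt\ge P-2\delta.
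\end{equation}

\smallskip\noindent\emph{Step 3: intersecting with unstable manifolds.}
We show that for almost every $t$,
\begin{equation}\label{e:key}
h^{(k,r)}_{\omega_t}(f)\ge\frac1mH_{\hat\mu_t}(a_1|\G).
\end{equation}
Fix a typical $t$ and work on $(\Omega,T,\hat\mu_t)$. Take $\xi$ from (LY) for $(g,\mu_t)$, and lift it to $\Omega$ through the coordinate $x$. Note that $f$ and $g$ have the same unstable manifolds. Let $\lambda'$ be the decomposition of $\mu_t$ into the conditional laws of $x$ given $\G\vee\xi$. Each of these laws is carried by $K_0\cap\xi(x)$, and $K_0$ is a $C^r$ $k$-disk. Push $\lambda'$ forward by $f^i$ for $0\le i<m$, and average. The result is a decomposition $\lambda$ of $\omega_t$ that is admissible for $h^{(k,r)}_{\omega_t}(f)$.

Let $c>0$. By (LY), there is a finite partition $\gamma\le\xi$ with $H_{\mu_t}(g^{-1}\gamma|\xi)>h_{\mu_t}(g)-c$. Put $\beta=\alpha\vee\gamma$. We have $a_0=\alpha(x)$ almost surely, so $\alpha\le\G$. Lemma \ref{l:super}, with $\HH=\xi$ and $h=h_{\mu_t}(g)$, gives
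\[
H_{\hat\mu_t}(T^{-1}\beta|\G\vee\xi)\ge H_{\hat\mu_t}(a_1|\G)-c.
\]
For $0\le i<m$ and any measure $\nu$,
\[
H_{f^i_*\nu}(\beta_0^{nm-1})=H_\nu(\beta_i^{nm+i-1})\ge H_\nu\Big(\bigvee_{p=1}^{n-1}g^{-p}\beta\Big).
\]
Integrate against $\lambda'$ and apply \eqref{e:chain} to the increasing $\sigma$-algebra $\G\vee\xi$. This yields
\[
\int H_\nu(\beta_0^{nm-1})\,d\lambda(\nu)\ge(n-1)\big(H_{\hat\mu_t}(a_1|\G)-c\big).
\]
Divide by $nm$, let $n\to\infty$, and then let $c\to0$. This proves \eqref{e:key}.

\smallskip\noindent\emph{Step 4: proof of the claim.}
By \eqref{e:key} and \eqref{e:lower}, for almost every $t$,
\[
\Phi(t)\le h^{(k,r)}_{\omega_t}(f)+\int\varphi\,d\omega_t\le P+\delta.
\]
So $P+\delta-\Phi$ is nonnegative, and its mean is at most $3\delta$ by \eqref{e:mean}. By Markov's inequality, there is a Borel set of parameters $t$, of measure at least $1-2\sqrt\delta$, on which \eqref{e:key} holds and $\Phi(t)\ge P-2\sqrt\delta$. Its image under $t\mapsto\omega_t$ is analytic and has $\tau$-measure at least $1-2\sqrt\delta$. This proves the claim, and with it the theorem.
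\end{proof}

\begin{proof}[Proof of Corollary C.1]
Let $\mu$ attain the maximum in Theorem C for $\varphi=0$. Since $Y$ has full $\mu$-measure, some $x\in Y$ satisfies the last assertion of that theorem. By definition, no $C^\infty$ $k$-disk has entropy larger than $h^k_{\rm top}(f)$.
\end{proof}

\end{document}
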